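\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark.~}}

\newcommand{\Zm}{\mathbb Z}
\newcommand{\Qm}{\mathbb Q}
\newcommand{\Cm}{\mathbb C}
\newcommand{\Fm}{\mathbb F}
\newcommand{\ZF}{\mathfrak Z}
\newcommand{\sF}{\mathfrak s}
\newcommand{\vv}{\mathrm v}
\newcommand{\rr}{\mathbf r}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

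\begin{document}

\title[Mirabolic restriction and Kirillov models]{Mirabolic restriction, Frobenius resultants and Kirillov models for $GL_n(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zelevinsky proved that an irreducible complex representation of $p$-adic $GL_n$ contains a single irreducible representation of the mirabolic group, and Bernstein proved the unitary counterpart, Kirillov's conjecture. Their arguments are tied to complex coefficients and to the split group. Modulo $\ell$, the generic case was settled by Matringe and Moss. Using resultants of Frobenius polynomials in the Bernstein centre, we treat all smooth representations of $GL_n(D)$ over any $\Zm[1/p,\mu_{p^\infty}]$-algebra. We obtain Kirillov models for all irreducible $\ell$-modular representations, and we show that an irreducible unitary representation of $GL_n(D)$ restricts to a finite multiple of an irreducible representation of the mirabolic group.
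\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $P_n\subset GL_n(F)$ be the mirabolic group. Zelevinsky \cite[6.8, 8.1]{Z} describes the restriction to $P_n$ of an irreducible complex representation $\pi$: its highest derivative $\pi^{(k)}$ is irreducible, and the representation of $P_n$ built from $\pi^{(k)}$ is the only irreducible $P_n$-submodule of $\pi$. For $k=n$ this is the existence of the Kirillov model, conjectured by Gelfand and Kazhdan and proved in \cite{BZ2}. The unitary counterpart is Kirillov's conjecture, that irreducible unitary representations stay irreducible on $P_n$. Existing proofs of such statements include the following.
\begin{itemize}
\item Those of \cite{BZ2,Z} combine the Gelfand--Kazhdan involution with a comparison of cuspidal supports, which uses that the twists of a cuspidal representation by the powers of $|\det|$ are pairwise distinct. Bernstein's proof \cite{B} of Kirillov's conjecture rests on a multiplicity one theorem coming from invariant distributions.

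\item Matringe and Moss \cite{MM}, answering a question of Vign\'eras \cite{V0}, deduce the existence of Kirillov models from the Rankin--Selberg functional equation. This works modulo $\ell\neq p$ and in families, for admissible modules whose Whittaker coinvariants are free of rank one.
\end{itemize}
Neither method covers all non-generic $\ell$-modular representations. Nor do they carry over as they stand to an inner form $GL_n(D)$, where Whittaker models are not unique and Kirillov's conjecture is false already for $n=2$. Kirillov theory for inner forms is developed in \cite{PR} for $n=2$, and in \cite{Cai} for the study of Speh representations.

The aim of this paper is to settle these cases. Call \emph{level} of a representation of $P_n\subset GL_n(D)$ the order of its highest non-zero derivative. Our main result, Theorem \ref{theo-level}, is that
\begin{quote}
\emph{for every smooth representation of $GL_n(D)$ over every $\Zm[1/p,\mu_{p^\infty}]$-algebra, the largest $P_n$-submodule of level at most $k$ is stable under $GL_n(D)$.}
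\end{quote}
No finiteness, genericity or banality is assumed. The theorem and its proof have three consequences.
\begin{itemize}
\item Every irreducible representation of $GL_n(D)$, complex or $\ell$-modular, has a Kirillov model with values in its highest derivative, and this derivative is a finite multiple of one irreducible representation. For $D=F$ the multiplicity is one, so both of Zelevinsky's theorems hold modulo every $\ell\neq p$, cf.\ Corollary \ref{coro-irr}.

\item For $F$ of characteristic zero, each non-zero block component of the restriction to $GL_{n-1}(F)$ of an irreducible $\ell$-modular representation of $GL_n(F)$ is indecomposable, cf.\ Corollary \ref{coro-indec}. Over $\Cm$ this is a theorem of Chan \cite{C}.

\item An irreducible unitary representation of $GL_n(D)$ restricts to a finite multiple of an irreducible representation of $P_n$, cf.\ Theorem \ref{theo-unit}. For $D=F$ this gives a proof of Kirillov's conjecture that does not use Bernstein's theorem on invariant distributions.
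\end{itemize}

The method is to restrict further to $GL_{n-1}(D)$, which lies both in $P_n$ and in the opposite mirabolic group. The idea of playing the two resulting filtrations against each other is due to Chan and Savin \cite{CS}. The new point is that the level can be read from the action of the Bernstein centres of $GL_n(D)$ and $GL_{n-1}(D)$. Roughly, on a piece of level $k$ the characteristic polynomials of Frobenius of the two groups share, up to a twist, a factor of degree exactly $d(n-k)$, where $d^2=\dim_FD$. This condition is expressed by resultants, cf.\ Proposition \ref{prop-r}, and does not depend on the choice of mirabolic group. Since the two mirabolic groups generate $GL_n(D)$, the theorem follows. The integral Frobenius polynomials come from the work of Fargues and Scholze \cite{FS}, in the form used in \cite{DHKM}.

\section{Representations of the mirabolic group}

Let $q$ be the cardinality of the residue field of $F$, and let $D$ be a central division algebra of dimension $d^2$ over $F$.

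\begin{nota}
We write
\begin{itemize}
\item $G_m=GL_m(D)$, $\vv=\mathrm{val}_F\circ\mathrm{Nrd}:G_m\to\Zm$, and $|g|=q^{-d\,\vv(g)}$, which is the module of $g$ acting on $D^m$;
\item $\Lambda=\Zm[1/p,\mu_{p^\infty}]$, and $\psi:D\to\Lambda^\times$ for the reduced trace followed by a fixed non-trivial smooth character of $F$;
\item $U_m\subset G_m$ for the upper unitriangular group, and $\theta(u)=\psi(\sum_i u_{i,i+1})$.
\end{itemize}
\end{nota}

Throughout, $A$ is a commutative $\Lambda$-algebra and all modules are smooth. We say that $A$ is \emph{$\ell$-adic} if it is also given the structure of a $\Zm_\ell[\sqrt q]$-algebra, for some prime $\ell\ne p$. An algebraically closed field of characteristic $\ell$ can be made $\ell$-adic. So can $\Cm$, by choosing $\overline\Qm_\ell\simeq\Cm$ and taking $\sqrt q>0$. \emph{Except in the definition of the level and in Theorem \ref{theo-level} and its corollary, $A$ is assumed to be $\ell$-adic.}

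For $s\in\frac12\Zm$ put $\sigma\{s\}=\sigma\otimes|\cdot|^s$. We denote by $i$ and $r$ the normalised induction and Jacquet functors for the upper block triangular parabolic subgroup with Levi factor $G_a\times G_b$, and by $\bar\imath$ and $\bar r$ those for the lower one.

Fix $n\geq2$. Let $P_n\subset G_n$ be the group of matrices with last row $(0,\dots,0,1)$. We have $P_n=H\ltimes V_n$, where $H=G_{n-1}$ and $V_n\simeq D^{n-1}$. For $1\le k\le n$ put
$$N_k=\Bigl\{\begin{pmatrix}1_{n-k}&*\\0&u\end{pmatrix}:u\in U_k\Bigr\},$$
and let $\theta_k$ be the character $\theta(u)$ of $N_k$. The $k$-th \emph{derivative} of an $A[P_n]$-module $\tau$ is the $A[G_{n-k}]$-module $\tau^{(k)}=\tau_{N_k,\theta_k}\{-k/2\}$. We write $[x]$ for the class in $\tau^{(k)}$ of $x\in\tau$. For an $A[G_{n-k}]$-module $\sigma$ put
$$S_k(\sigma)=\ind_{G_{n-k}N_k}^{P_n}\bigl(\sigma\{k/2\}\otimes\theta_k\bigr)\ \subset\
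\widehat S_k(\sigma)=\Ind_{G_{n-k}N_k}^{P_n}\bigl(\sigma\{k/2\}\otimes\theta_k\bigr),$$
where $\ind$ and $\Ind$ are unnormalised compact and smooth induction. We recall two facts.
\begin{itemize}
\item[(M1)] Derivatives are exact and commute with direct sums and extension of scalars. The functor $S_k$ is exact, and $S_k(\sigma)^{(j)}$ is $\sigma$ for $j=k$ and zero otherwise.
\item[(M2)] Every $\tau$ has a functorial filtration whose graded pieces, starting from the bottom, are $S_n(\tau^{(n)}),\dots,S_1(\tau^{(1)})$.
\end{itemize}
For $D=F$ see \cite[\S5]{BZ1} and \cite[\S3]{BZ2}, and \cite[Proposition 2.3]{MM} for rings of coefficients. The proof is the same for $D$. The Fourier transform identifies $A[V_n]$-modules with sheaves of $A$-modules on the space $D^{n-1}$ of $\Lambda$-valued characters of $V_n$. On this space $H$ has two orbits, with stabilisers $H$ and $P_{n-1}$, and one concludes by the open--closed exact sequence and induction on $n$.

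\begin{defi}
The module $\tau$ has \emph{level $\le k$} if $\tau_{N_j,\theta_j}=0$ for all $j>k$. The least such $k\geq 0$ is its \emph{level}. We write $\tau_{\le k}$ for the largest submodule of level $\le k$. The level of a $G_n$-module is that of its restriction to $P_n$.
\end{defi}

By (M1), modules of level $\le k$ are stable under subquotients, extensions and sums. By (M2), only the zero module has level $0$. Thus
$$0=\tau_{\le0}\subset\tau_{\le1}\subset\dots\subset\tau_{\le n}=\tau.$$
Suppose that $\tau$ has level $\le k$. Then $S_k(\tau^{(k)})$ is a submodule of $\tau$, and the quotient has level $\le k-1$. The kernel of the \emph{Kirillov map}
\begin{equation}\label{eq-kir}
\tau\longrightarrow\widehat S_k(\tau^{(k)}),\qquad x\longmapsto\bigl(g\mapsto[gx]\bigr),
\end{equation}
is the largest submodule with zero $k$-th derivative, that is, $\tau_{\le k-1}$. Note also that, by (M1) and (M2), $S_k(\sigma)$ is irreducible whenever $\sigma$ is.

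\begin{nota}
Let $\bar P_n\supset H$ be the group of matrices with last column ${}^t(0,\dots,0,1)$. Exchanging rows and columns, and replacing $\{s\}$ by $\{-s\}$, we define for $A[\bar P_n]$-modules the derivatives ${}^{(k)}\tau$, the functors $S'_k\subset\widehat S'_k$ and the filtration ${}_{\le k}\tau$. They have the same properties.
\end{nota}

The subgroup generated by $P_n$ and $\bar P_n$ contains $H$ and all elementary matrices, so it is $G_n$.

\section{Frobenius polynomials in the Bernstein centre}

Let $\ZF_m$ be the centre of the category of $\Zm_\ell[\sqrt q][G_m]$-modules. It acts $A$-linearly on every $A[G_m]$-module.

\begin{prop}[Fargues--Scholze]\label{prop-FS}
There are polynomials
$$\chi_m(X)=X^{dm}+c_1X^{dm-1}+\dots+c_{dm}\in\ZF_m[X]$$
with the following properties.
\begin{itemize}
\item[(F1)] For a $G_a\times G_b$-module $Y$, the polynomial $\chi_{a+b}$ acts on $i(Y)$ and on $\bar\imath(Y)$ through the action of $\chi_a\chi_b$ on $Y$.
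\item[(F2)] The coefficient $c_{dm}$ is invertible.
\item[(F3)] For every open pro-$p$ subgroup $K$, the coefficient $c_j$ acts on $K$-fixed vectors by an element $c_je_K$ of the Hecke algebra supported on $\vv^{-1}(j)$.
\end{itemize}
\end{prop}

\begin{proof}
Fargues and Scholze construct a ring homomorphism from the excursion algebra of $G_m$ to $\ZF_m$, compatible with normalised parabolic induction, cf.\ \cite[Chapter IX]{FS} and \cite[\S1]{DHKM}. The parameters that it attaches to irreducible $\overline\Qm_\ell$-representations are compatible with products of groups and with twists by characters \cite[Theorem I.9.6]{FS}. Let $\mathrm{Fr}$ be an element of the Weil group corresponding to a uniformiser under class field theory, and let $\chi_m$ be the image of $\det(X-\varphi(\mathrm{Fr}))$, the dual group being $GL_{dm}$. Property (F2) is then clear.

An element of a Hecke algebra over $\Zm_\ell[\sqrt q]$ is determined by its action on irreducible $\overline\Qm_\ell$-representations. So the image of $\det(X-\varphi(\mathrm{Fr}))$ for the group $G_a\times G_b$ is $\chi_a\chi_b$, which gives (F1). Likewise the relation $c_j(\pi\otimes u^{\vv})=u^jc_j(\pi)$ gives $u^{\vv}\cdot c_je_K=u^jc_je_K$ for all $u\in\overline\Qm_\ell^\times$, whence (F3).
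\end{proof}

\rem Only these three properties will be used. Over $\Cm$ one may replace $\chi_m$ by the polynomial whose value on the cuspidal support $\rho_1,\dots,\rho_t$ is $\prod_j(X^{da_j}-\omega_{\rho_j}(\varpi))$. Here $\rho_j$ is a representation of $G_{a_j}$ with central character $\omega_{\rho_j}$, and $\varpi$ is a uniformiser of $F$. Our results over $\Cm$ thus need only the classical Bernstein centre.

\smallskip
For $h$ monic of degree $e$ put $h^{[u]}(X)=u^eh(X/u)$. By (F3), $\chi_m$ acts on $\sigma\otimes u^{\vv}$ as $\chi_m^{[u]}$ acts on $\sigma$. Applying (F1) to the surjective composite $\pi\to i\,r(\pi)\to r(\pi)$, and to its analogue for $\bar r$, we get
\begin{equation}\label{eq-jacquet}
\chi_{a+b}=\chi_a\chi_b\quad\text{on } r(\pi)\text{ and on }\bar r(\pi).
\end{equation}

\begin{nota}
Let $h,f$ be polynomials over a commutative ring $R$, with $h$ monic. Define $\epsilon_j(h,f)\in R$ by
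$$\det\bigl(1+tf\mid R[X]/(h)\bigr)=\sum_j\epsilon_j(h,f)\,t^j.$$
Thus $\epsilon_j(h,f)$ is the $j$-th elementary symmetric function of the values of $f$ at the roots of $h$. It is zero for $j>\deg h$. For $j=\deg h$ it is the resultant $\Res(h,f)$.
\end{nota}

If $h=h_1h_2$ with $h_1,h_2$ monic, the determinant for $h$ is the product of those for $h_1$ and $h_2$. Hence
\begin{equation}\label{eq-eps}
\epsilon_j(h_1h_2,f)=\epsilon_j(h_2,f)\quad\text{if } h_1\text{ divides } f.
\end{equation}

Until the end of \S\ref{para-ind}, $B$ is an $\ell$-adic ring and $f\in B[X]$ is monic with $f(0)\in B^\times$.

\begin{defi}
A $B[G_a]$-module $\rho$ is \emph{subordinate to $f$} if $\chi_a$ divides $f$ over the image of $B\otimes\ZF_a$ in $\End(\rho)$.
\end{defi}

This means that the coefficients of the remainder of $f$ modulo $\chi_a$ annihilate $\rho$, so the property passes to subquotients. By (\ref{eq-jacquet}), a Jacquet module of a subordinate module is subordinate for each factor of the Levi subgroup.

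\section{Representations induced from Gelfand--Graev modules}
\label{para-ind}

The argument rests on two lemmas. Lemma \ref{lem-inj} says that a resultant acts injectively on Whittaker functions with half-bounded support. Lemma \ref{lem-geom} says that the same resultant kills all terms but one in the geometric lemma. We fix $k$ and put
$$a=n-k,\qquad b=k-1,\qquad T=\Res(\chi_b,f)\in B\otimes\ZF_b.$$

\begin{nota}
For a $B[G_a]$-module $\rho$, consider the $G_a\times G_b$-module $\Ind_{G_a\times U_b}^{G_a\times G_b}(\rho\otimes\theta)$, viewed as a space of functions $G_b\to\rho$. Let $\Gamma_b^+(\rho)$ (resp.\ $\Gamma_b^-(\rho)$) be the submodule of functions on whose support $\vv$ is bounded below (resp.\ above). Both contain $\rho\otimes\Gamma_b$, where $\Gamma_b=\ind_{U_b}^{G_b}\theta$ is the Gelfand--Graev module.
\end{nota}

\begin{lemm}\label{lem-res}
Let $\sigma$ be a $B[G_a]$-module. As $B[H]$-modules, functorially in $\sigma$,
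\begin{align*}
S_k(\sigma)&\simeq i\bigl(\sigma\{\tfrac12\}\otimes\Gamma_b\bigr),&
\widehat S_k(\sigma)&\hookrightarrow i\bigl(\Gamma_b^+(\sigma\{\tfrac12\})\bigr),\\
S'_k(\sigma)&\simeq\bar\imath\bigl(\sigma\{-\tfrac12\}\otimes\Gamma_b\bigr),&
\widehat S'_k(\sigma)&\hookrightarrow\bar\imath\bigl(\Gamma_b^-(\sigma\{-\tfrac12\})\bigr).
\end{align*}
\end{lemm}

\begin{proof}
Since $P_n=V_nH$ and $V_n\subset N_k$, a function $W\in\widehat S_k(\sigma)$ is determined by its restriction to $H$. Send it to
$$h\longmapsto\Bigl(g\mapsto|g|^{a/2}\,W\bigl(\diag(1_a,g,1)h\bigr)\Bigr).$$
By induction in stages this gives the first isomorphism. It gives the first embedding once we check the condition on supports, for which we may take $h=1$.

Write $g=ut\kappa$ with $u\in U_b$, $t=\diag(t_1,\dots,t_b)$ and $\kappa\in GL_b(\mathcal O_D)$, and put $t_{b+1}=1$. The function $W$ is right invariant under the intersection with $P_n$ of a principal congruence subgroup, of level $\mathfrak p_D^e$ say, and $\kappa$ normalises this group. Hence $W(\diag(1_a,g,1))$ is killed by $1-\psi(t_jxt_{j+1}^{-1})$ for all $x\in\mathfrak p_D^e$ and $1\le j\le b$. Now $1-\zeta\in\Lambda^\times$ for every non-trivial $p$-power root of unity $\zeta$. So on the support the differences $\vv(t_j)-\vv(t_{j+1})$ are bounded below, and therefore so is $\vv(g)$.

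For $\bar P_n$ one finds $\psi(t_{j+1}xt_j^{-1})$ instead, so $\vv(g)$ is bounded above. Left translation by the antidiagonal permutation matrix of $G_b$ then replaces the lower unitriangular group by $U_b$.
\end{proof}

The use of polynomials with invertible extreme coefficients in the next lemma is borrowed from Rankin--Selberg theory over rings, cf.\ \cite[\S3]{MM}.

\begin{lemm}\label{lem-inj}
For every $B[G_a]$-module $\rho$, the element $T$ acts injectively on $\Gamma_b^+(\rho)$ and on $\Gamma_b^-(\rho)$.
\end{lemm}

\begin{proof}
Give $c_j$ the weight $j$, and write $T=T_0+\dots+T_N$ with $T_j$ homogeneous of weight $j$ and $N=db\deg f$. Since $T$ is the product of the values of $f$ at the roots of $\chi_b$,
$$T_0=f(0)^{db},\qquad T_N=\pm\, c_{db}^{\deg f},$$
and both are invertible. For a function $W$, let $W_s$ be its product with the characteristic function of $\vv^{-1}(s)$. By (F3) we have $(T_jW)_s=T_j(W_{s+j})$.

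Let $W\neq0$. If $W\in\Gamma_b^+(\rho)$ and $s$ is minimal with $W_s\neq0$, then $(TW)_{s-N}=T_N(W_s)\neq0$. If $W\in\Gamma_b^-(\rho)$ and $s$ is maximal with $W_s\ne0$, then $(TW)_s=T_0(W_s)\neq0$.
\end{proof}

\begin{lemm}\label{lem-geom}
Let $Y$ be a $B[G_a\times G_b]$-module which is subordinate to $f$ as a $G_a$-module. Then $T^b$ kills the cokernels of the natural injections $Y\to\bar r\,i(Y)$ and $Y\to r\,\bar\imath(Y)$, and the kernel of the natural surjection $r\,i(Y)\to Y$.
\end{lemm}

\begin{proof}
We use the geometric lemma \cite[2.12]{BZ2}; see \cite[\S2]{Dat} for general coefficients. Each of the three composite functors has a filtration indexed by $0\le j\le\min(a,b)$. The term $j=0$ is $Y$. It comes from the open double coset in the first two cases and from the closed one in the third.

The term of index $j\geq1$ is obtained by taking a Jacquet module of $Y$ for the Levi subgroup $(G_{a-j}\times G_j)\times(G_j\times G_{b-j})$, exchanging the two factors $G_j$, and inducing back to $G_a\times G_b$. As a $G_b$-module it is therefore induced from a $G_j\times G_{b-j}$-module in which the factor $G_j$ comes from $G_a$. That module is subordinate to $f$ for $G_j$. By (F1) and (\ref{eq-eps}), $T$ acts on the term as $\epsilon_{db}(\chi_{b-j},f)=0$.
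\end{proof}

\begin{nota}
For $B[G_a]$-modules $\rho$ and $\rho'$, let $t_\rho(\rho')\subset\rho'$ be the sum of the images of all homomorphisms $\rho\to\rho'$.
\end{nota}

\begin{coro}\label{coro-trace}
Suppose that $\rho$ is subordinate to $f$. Then every homomorphism of $B[H]$-modules
$$i(\rho\otimes\Gamma_b)\longrightarrow\bar\imath\bigl(\Gamma_b^\pm(\rho')\bigr)$$
takes its values in $\bar\imath\bigl(\Gamma_b^\pm(t_\rho(\rho'))\bigr)$. The same holds with $i$ and $\bar\imath$ exchanged.
\end{coro}

\begin{proof}
By Frobenius reciprocity the homomorphism corresponds to a $G_a\times G_b$-map
$$\beta:\bar r\,i(\rho\otimes\Gamma_b)\longrightarrow\Gamma_b^\pm(\rho').$$
We must show that its composite $\beta'$ with $\Gamma_b^\pm(\rho')\to\Gamma_b^\pm(\rho'/t_\rho(\rho'))$ is zero. For $\phi\in\Gamma_b$ and $g\in G_b$, the map $x\mapsto\beta(x\otimes\phi)(g)$ is a homomorphism $\rho\to\rho'$. So $\beta'$ vanishes on the submodule $\rho\otimes\Gamma_b$. By Lemma \ref{lem-geom} its image is killed by $T^b$, and by Lemma \ref{lem-inj} this image is zero. The other case is identical.
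\end{proof}

\section{The filtration by level}

We now take
$$B=A\otimes_{\Zm_\ell[\sqrt q]}\ZF_n,\qquad f=\chi_n^{[q^{d/2}]}\,\chi_n^{[q^{-d/2}]}\in B[X].$$
The polynomial $f$ is monic, and $f(0)$ is invertible by (F2). Every $A[G_n]$-module $\pi$ is a $B[G_n]$-module. The submodules $\pi_{\le k}$ and ${}_{\le k}\pi$ are stable under $B$, since they are stable under all endomorphisms of $\pi$.

\begin{lemm}\label{lem-sub}
The modules $\pi^{(k)}\{\frac12\}$ and ${}^{(k)}\pi\{-\frac12\}$ are subordinate to $f$.
\end{lemm}

\begin{proof}
The derivative $\pi^{(k)}$ is the module of $(U_k,\theta)$-coinvariants of the $G_{n-k}\times G_k$-module $r(\pi)$. By (\ref{eq-jacquet}), $\chi_n=\chi_{n-k}\chi_k$ on $r(\pi)$. So the remainder of $\chi_n$ modulo $\chi_{n-k}$ kills $r(\pi)$, and hence $\pi^{(k)}$. Since $|\cdot|^{1/2}=(q^{-d/2})^{\vv}$, it follows that on $\pi^{(k)}\{\frac12\}$ the polynomial $\chi_{n-k}$ divides $\chi_n^{[q^{-d/2}]}$, hence $f$. The second case uses $\bar r$ and the other factor of $f$.
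\end{proof}

\begin{nota}
For $1\le k\le n$ put $\rr_k=\epsilon_{d(k-1)}(\chi_{n-1},f)\in B\otimes\ZF_{n-1}$. This element acts on every $B[H]$-module and commutes with every homomorphism of such modules.
\end{nota}

\begin{prop}\label{prop-r}
\begin{itemize}
\item[(i)] Let $\rho$ be a $B[G_{n-k}]$-module subordinate to $f$. On $i(\Gamma_{k-1}^\pm(\rho))$ and on $\bar\imath(\Gamma_{k-1}^\pm(\rho))$, the element $\rr_j$ is zero for $j>k$, while $\rr_k$ is induced by $T=\Res(\chi_{k-1},f)$ and is injective.

\item[(ii)] Let $\tau$ be a $B[P_n]$-subquotient of an $A[G_n]$-module $\pi$. On $\tau_{\le k}/\tau_{\le k-1}$, the element $\rr_j$ is zero for $j>k$ and $\rr_k$ is injective. Consequently
\begin{equation}\label{eq-spectral}
\tau_{\le k}=\bigl\{x\in\tau:\ \rr_j^{\,n}x=0\text{ for all } j>k\bigr\}.
\end{equation}

\item[(iii)] The statements of (ii) also hold for $B[\bar P_n]$-subquotients and the filtration ${}_{\le k}\tau$.
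\end{itemize}
\end{prop}

\begin{proof}
(i) By (F1), $\chi_{n-1}$ acts through $\chi_{n-k}\chi_{k-1}$, and $\chi_{n-k}$ divides $f$ on $\Gamma_{k-1}^\pm(\rho)$. By (\ref{eq-eps}), $\rr_j$ is induced by $\epsilon_{d(j-1)}(\chi_{k-1},f)$. This is zero for $j>k$ and equals $T$ for $j=k$. Injectivity follows from Lemma \ref{lem-inj}.

(ii) Put $\rho=(\tau_{\le k})^{(k)}\{\frac12\}$. It is a subquotient of $\pi^{(k)}\{\frac12\}$, so it is subordinate to $f$ by Lemma \ref{lem-sub}. The Kirillov map (\ref{eq-kir}) and Lemma \ref{lem-res} embed $\tau_{\le k}/\tau_{\le k-1}$ in $i(\Gamma_{k-1}^+(\rho))$, and (i) gives the first assertion.

If $j>k$, then $\rr_j$ kills each of the $k$ graded pieces of $\tau_{\le k}$, so $\rr_j^{\,n}$ kills $\tau_{\le k}$. If $x\notin\tau_{\le k}$, there is $j>k$ such that $x$ lies in $\tau_{\le j}$ but not in $\tau_{\le j-1}$. As $\rr_j$ is injective on $\tau_{\le j}/\tau_{\le j-1}$, we get $\rr_j^{\,n}x\ne0$.

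(iii) The proof is the same, with $\bar\imath$ and $\Gamma^-_{k-1}$.
\end{proof}

\begin{theo}\label{theo-level}
Let $A$ be any commutative $\Lambda$-algebra and $\pi$ any smooth $A[G_n]$-module. For every $k$ we have $\pi_{\le k}={}_{\le k}\pi$, and this submodule is stable under $G_n$.
\end{theo}

\begin{proof}
Suppose first that $A$ is $\ell$-adic. By Proposition \ref{prop-r}, both submodules are given by the right side of (\ref{eq-spectral}). They are therefore equal, and stable under $P_n$ and $\bar P_n$, which generate $G_n$.

In general, let $\pi'$ be the $G_n$-submodule generated by $\pi_{\le k}$. For $\ell\neq p$, the module $\pi'\otimes_\Zm\Zm_\ell[\sqrt q]$ is generated by a $P_n$-submodule of level $\le k$. By the first case it has level $\le k$ for both mirabolic groups. Coinvariants commute with this extension of scalars, and a $\Zm[1/p]$-module is zero if its tensor product with $\Zm_\ell[\sqrt q]$ is zero for every $\ell\neq p$. So $\pi'$ has level $\le k$ for both groups. Hence $\pi'=\pi_{\le k}\subset{}_{\le k}\pi$, and the reverse inclusion follows by symmetry.
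\end{proof}

\begin{coro}
Let $\pi$ have level $k$, and suppose that it has no non-zero $G_n$-submodule of smaller level. Then the Kirillov map $\pi\to\widehat S_k(\pi^{(k)})$ is injective.
\end{coro}

\begin{proof}
Its kernel $\pi_{\le k-1}$ is a $G_n$-submodule.
\end{proof}

\rem For $k=n$ the corollary applies to every non-zero submodule of $\Ind_{U_n}^{G_n}(\theta\otimes M)$, where $M$ is any $A$-module. The case where $D=F$ and $\pi$ is an admissible, finitely generated module with $\pi^{(n)}$ free of rank one is the main theorem of \cite{MM}.

\section{Highest derivatives of irreducible representations}

We keep $B$ and $f$ as in the previous section. The next proposition refines Theorem \ref{theo-level} by taking the $k$-th derivative into account.

\begin{prop}\label{prop-der}
Let $\pi$ be an $A[G_n]$-module of level $\le k$ and $\sigma$ a $B[G_{n-k}]$-module. Then
$$\pi[\sigma]:=\bigl\{x\in\pi:\ [gx]\in t_\sigma(\pi^{(k)})\text{ for all } g\in P_n\bigr\}$$
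is a $G_n$-submodule of $\pi$, and its $k$-th derivative is $t_\sigma(\pi^{(k)})$.
\end{prop}

We first draw two consequences, and prove the proposition at the end of the section.

\begin{coro}\label{coro-irr}
Let $C$ be either $\Cm$ or an algebraically closed field of positive characteristic $\ell\neq p$. Let $\pi$ be an irreducible $C[G_n]$-module of level $k$.
\begin{itemize}
\item[(i)] The Kirillov map $\pi\to\widehat S_k(\pi^{(k)})$ is injective.
\item[(ii)] We have $\pi^{(k)}\simeq\sigma^{\oplus m}$ for an irreducible $C[G_{n-k}]$-module $\sigma$ and an integer $m\geq1$.
\item[(iii)] The $P_n$-socle of $\pi$ is $S_k(\sigma)^{\oplus m}$, and it meets every non-zero $P_n$-submodule.
\item[(iv)] If $D=F$, then $m=1$. Thus $\pi^{(k)}$ is irreducible, $\pi$ has a unique irreducible $P_n$-submodule, and $\End_{P_n}(\pi)=C$.
\end{itemize}
\end{coro}

\begin{proof}
(i) By Theorem \ref{theo-level}, $\pi_{\le k-1}$ is a proper $G_n$-submodule, hence zero.

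(ii) The module $\pi$ is admissible and its Jacquet modules have finite length \cite[II.2.8, II.5.13]{V1}. The $(U_k,\theta)$-coinvariants of an irreducible $C[G_k]$-module are finite dimensional \cite[\S1]{HV}. So $\pi^{(k)}$ has finite length. Let $\sigma$ be an irreducible submodule. By Schur's lemma $\ZF_n$ acts on $\pi$ by scalars, so $\sigma$ is a $B$-submodule. By Proposition \ref{prop-der}, $\pi[\sigma]$ is a non-zero $G_n$-submodule. Hence it is $\pi$, and $\pi^{(k)}=t_\sigma(\pi^{(k)})$ is a sum of copies of $\sigma$.

(iii) The submodule $S_k(\pi^{(k)})\simeq S_k(\sigma)^{\oplus m}$ is semisimple. By (i), a non-zero $P_n$-submodule $\tau$ has $\tau^{(k)}\neq0$, so it contains the non-zero submodule $S_k(\tau^{(k)})$ of $S_k(\pi^{(k)})$.

(iv) We use the uniqueness of the highest degenerate Whittaker model: if one starts from an irreducible representation of $GL_n(F)$ and takes highest derivatives until reaching $GL_0$, the resulting space has dimension one. This is \cite[\S8]{Z} over $\Cm$ and \cite[V.5--V.12]{V2} modulo $\ell$. By (ii) the dimension is divisible by $m$, so $m=1$. Finally, a $P_n$-endomorphism of $\pi$ acts on $\pi^{(k)}$ by a scalar. After subtracting this scalar, its image has level $\le k-1$, and is zero by (i).
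\end{proof}

Recall that the blocks of the category of $\overline\Fm_\ell[GL_m(F)]$-modules are indexed by the inertial classes of supercuspidal supports, cf.\ \cite{V2,H1}.

\begin{coro}\label{coro-indec}
Let $F$ be a finite extension of $\Qm_p$ and $\pi$ an irreducible $\overline\Fm_\ell[GL_n(F)]$-module, with $\ell\ne p$. Then $\End_{H}(\pi)$ is commutative, and each non-zero block component of the restriction of $\pi$ to $H=GL_{n-1}(F)$ is indecomposable.
\end{coro}

\begin{proof}
Let $k$ be the level of $\pi$, and put $b=k-1$ and $\rho=\pi^{(k)}\{\frac12\}$, which is irreducible. As $\ZF_n$ acts by scalars, we may regard $f$ as a polynomial over $\overline\Fm_\ell$, and $\rr=\rr_k$ commutes with $\End_H(\pi)$. By Proposition \ref{prop-r}, $\rr$ is injective on $\pi$ and $\rr^n\pi\subset S_k(\pi^{(k)})$. Hence
$$\pi\subset\pi[\rr^{-1}]\simeq i(\rho\otimes\Gamma'),\qquad\Gamma'=\Gamma_b[T^{-1}],$$
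and $\End_H(\pi)$ is a subring of $\End_H(i(\rho\otimes\Gamma'))$. Since $T$ is invertible on $\Gamma'$, Frobenius reciprocity, Lemma \ref{lem-geom} and Schur's lemma give
$$\End_H\bigl(i(\rho\otimes\Gamma')\bigr)=\End_{G_{n-k}\times G_b}(\rho\otimes\Gamma')=\End_{G_b}(\Gamma').$$

Decompose $\Gamma_b=\bigoplus_\sF\Gamma_\sF$ into blocks. Over the Witt vectors of $\overline\Fm_\ell$, Helm shows that the $\sF$-component of the Gelfand--Graev module is finitely generated and projective, and that its endomorphism ring is the centre of the block \cite[\S\S5--6]{H2}. So $\End(\Gamma_\sF)$ is the reduction $Z_\sF$ of this centre modulo $\ell$, and $\End(\Gamma_\sF[T^{-1}])=Z_\sF[T^{-1}]$. This proves commutativity.

The algebra $Z_\sF$ is of finite type, and its $\overline\Fm_\ell$-points are the supercuspidal supports in $\sF$ \cite[Corollary 12.12]{H1}. Induce the universal unramified twist of one such support. The Whittaker coinvariants of the result are free of rank one over the ring of functions on the torus of unramified characters. The action of $Z_\sF$ on them defines a morphism from this torus to $\mathrm{Spec}\,Z_\sF$, which is surjective on closed points. Thus $\mathrm{Spec}\,Z_\sF$ is irreducible, and $Z_\sF[T^{-1}]$ has no non-trivial idempotent.

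Finally, $i(\rho\otimes\Gamma_\sF[T^{-1}])$ lies in the block obtained by adding to $\sF$ the inertial support of $\rho$, and distinct $\sF$ give distinct blocks. So the endomorphism ring of a non-zero block component of $\pi$ is a subring of a single $Z_\sF[T^{-1}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-der}]
Put $t=t_\sigma(\pi^{(k)})$. The $B[P_n]$-submodule $\pi[\sigma]$ contains $S_k(t)$, and its image in $\pi^{(k)}$ lies in $t$. So its $k$-th derivative is $t$, and $\pi[\sigma]/S_k(t)$ has level $\le k-1$. By Proposition \ref{prop-r}(ii),
\begin{equation}\label{eq-inS}
\rr_k^{\,n}\,\pi[\sigma]\subset S_k(t).
\end{equation}

By Theorem \ref{theo-level}, $\pi$ also has level $\le k$ for $\bar P_n$. Put $t'=t_{\sigma\{1\}}({}^{(k)}\pi)$, and let $\pi'[\sigma]$ be the set of $x\in\pi$ such that the class of $gx$ in ${}^{(k)}\pi$ lies in $t'$ for all $g\in\bar P_n$. It is stable under $\bar P_n$. By Lemma \ref{lem-res} it is the kernel of the $B[H]$-linear composite
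$$\alpha:\ \pi\longrightarrow\bar\imath\Bigl(\Gamma_{k-1}^-\bigl({}^{(k)}\pi\{-\tfrac12\}\bigr)\Bigr)
\longrightarrow\bar\imath\Bigl(\Gamma_{k-1}^-\bigl(({}^{(k)}\pi/t')\{-\tfrac12\}\bigr)\Bigr),$$
where the first arrow is the Kirillov map of $\bar P_n$.

We have $S_k(t)\simeq i(t\{\frac12\}\otimes\Gamma_{k-1})$, and $t\{\frac12\}$ is subordinate to $f$ by Lemma \ref{lem-sub}. As $t$ is a sum of images of $\sigma$, every homomorphism $t\{\frac12\}\to{}^{(k)}\pi\{-\frac12\}$ takes its values in $t'\{-\frac12\}$. By Corollary \ref{coro-trace}, $\alpha$ vanishes on $S_k(t)$. By Lemma \ref{lem-sub} and Proposition \ref{prop-r}(i), $\rr_k$ is injective on the target of $\alpha$. So (\ref{eq-inS}) shows that $\alpha$ vanishes on $\pi[\sigma]$, that is, $\pi[\sigma]\subset\pi'[\sigma]$.

Exchanging the two mirabolic groups gives the reverse inclusion. Hence $\pi[\sigma]$ is stable under $P_n$ and $\bar P_n$, and so under $G_n$.
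\end{proof}

\section{Restriction of unitary representations}

The same reasoning applies to Hilbert spaces, with the following density statement in place of Lemma \ref{lem-inj}. In this section $A=\Cm$.

\begin{lemm}\label{lem-dense}
Let $h\in\Cm[X]$ be monic with $h(0)\neq0$. Then $\Res(\chi_b,h)\,\Gamma_b$ is dense in $L^2(U_b\backslash G_b,\theta)$.
\end{lemm}

\begin{proof}
Fix an open pro-$p$ subgroup $K$, and let $\mathcal L$ be the space of $K$-fixed vectors in $L^2(U_b\backslash G_b,\theta)$. The $c_je_K$ are central in the Hecke algebra, so they act on $\mathcal L$ as commuting bounded normal operators. Their joint spectral measure lives on the space of monic polynomials of degree $db$. For a finite set $Z\subset\Cm^\times$, let $E_Z$ be the spectral projection attached to the polynomials having a root in $Z$. Take for $Z$ the set of roots of $h$. The orthogonal complement of $\Res(\chi_b,h)\mathcal L$ is then the image of $E_Z$. Since $\Gamma_b^K$ is dense in $\mathcal L$, it suffices to show that $E_Z=0$.

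For $|u|=1$, multiplication by $u^{\vv}$ is a unitary operator $M_u$ on $\mathcal L$, strongly continuous in $u$. By (F3) we have $M_u^{-1}c_jM_u=u^jc_j$, so $M_uE_ZM_u^{-1}=E_{uZ}$. Let $x$ be in the image of $E_Z$ and let $\varepsilon>0$. Choose $u_0,\dots,u_{db}$ of modulus one such that the sets $u_jZ$ are pairwise disjoint and $\|M_{u_j}x-x\|<\varepsilon$. As $M_{u_j}x$ lies in the image of $E_{u_jZ}$, we have $\|E_{u_jZ}x-x\|<\varepsilon$. A polynomial of degree $db$ cannot have a root in each of $db+1$ disjoint sets, so $\prod_jE_{u_jZ}=0$. Therefore $\|x\|\le(db+1)\varepsilon$, and $x=0$.
\end{proof}

\begin{theo}\label{theo-unit}
Let $\mathcal H$ be an irreducible unitary representation of $GL_n(D)$ and $\pi$ its irreducible module of smooth vectors. Let $k$ be the level of $\pi$, and write $\pi^{(k)}\simeq\sigma^{\oplus m}$ as in Corollary \ref{coro-irr}. Then $\sigma\{\frac12\}$ is unitarisable, and the restriction of $\mathcal H$ to $P_n$ is the sum of $m$ copies of the irreducible representation unitarily induced from the representation $\sigma\{\frac12\}\otimes\theta_k$ of $G_{n-k}N_k$.
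\end{theo}

\begin{proof}
Put $S=S_k(\pi^{(k)})$ and $S'=S'_k({}^{(k)}\pi)$, which are subspaces of $\pi$. We first identify their closures, and then show that these closures coincide.

\smallskip
(i) Write $*$ for the smooth Hermitian dual. By the duality between compact and smooth induction \cite[2.25]{BZ1}, we have $S^*=\widehat S_k\bigl((\pi^{(k)})^*\{-1\}\bigr)$, the pairing being integration over $G_{n-k}N_k\backslash P_n$. Frobenius reciprocity and (M1) give
$$\Hom_{P_n}(S,S^*)=\Hom_{G_{n-k}}(\rho,\rho^*),\qquad\rho=\pi^{(k)}\{\tfrac12\}.$$
So the inner product of $\mathcal H$, restricted to $S$, is obtained by integrating an invariant sesquilinear form on $\rho$. Testing on functions supported in a small neighbourhood of the base point shows that this form is positive definite. Thus $\rho$ is an orthogonal sum of $m$ copies of the unitarisable module $\sigma\{\frac12\}$, and the closure of $S$ is the sum of $m$ copies of the induced representation in the statement. That representation is irreducible, by Mackey's theorem applied $k-1$ times to the semidirect products $P_j=G_{j-1}\ltimes V_j$.

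Under the isomorphism $S\simeq i(\rho\otimes\Gamma_{k-1})$ of Lemma \ref{lem-res}, the inner product is the usual one, induced from that of $\rho$ and the $L^2$ product on $\Gamma_{k-1}$. The same description holds for $S'$.

\smallskip
(ii) The quotients $\pi/S$ and $\pi/S'$ have level $\le k-1$ for $P_n$ and $\bar P_n$ respectively. By Proposition \ref{prop-r},
$$\rr_k^{\,n}\pi\subset S\cap S'.$$
As $\ZF_n$ acts by scalars, we regard $f$ as a complex polynomial. On $S$ the element $\rr_k^{\,n}$ is induced by $T^n=\Res(\chi_{k-1},f^n)$. By Lemma \ref{lem-dense}, $\rho\otimes T^n\Gamma_{k-1}$ is dense in $\rho\otimes\Gamma_{k-1}$. Parabolic induction preserves density of submodules, because the $K$-fixed vectors of an induced module form a finite orthogonal sum of spaces of fixed vectors of the inducing module. So $\rr_k^{\,n}S$, and a fortiori $S\cap S'$, is dense in $S$. In the same way $S\cap S'$ is dense in $S'$.

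Hence $S$ and $S'$ have the same closure. It is non-zero and stable under $P_n$ and $\bar P_n$, so it is $\mathcal H$, and the theorem follows from (i).
\end{proof}

\rem For $D=F$ we have $m=1$, and we recover the theorem of Bernstein \cite{B}. For $D\neq F$ the multiplicity cannot be removed. If $k=n$, then $m$ is the dimension of $\pi_{U_n,\theta}$. For an irreducible representation of $GL_2(D)$ induced from representations $\tau_1,\tau_2$ of $D^\times$, this dimension is $\dim\tau_1\cdot\dim\tau_2$, cf.\ \cite{PR}.

\end{document}
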